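# The conductor of a hypergeometric motive at a wild prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Roberts and Rodriguez Villegas on the conductor exponents of hypergeometric motives at wild primes, in every rank and at every prime. When the valuation of the parameter is prime to $p$, we also identify the Euler factor and obtain a closed formula for the conductor exponent. This case uses a test resembling Adolphson and Sperber's nondegeneracy relative to a lattice, applied with the uniformizer as an extra variable. For the remaining parameters we prove a semicontinuity theorem for Swan conductors in mixed characteristic.

## 1. Introduction

### 1.1 The conjecture

Let $\gamma_1,\dots,\gamma_l$ be nonzero integers with sum $0$ and gcd $1$, no two of which sum to $0$. Write, in lowest terms,
$$\frac{\prod_{\gamma_i<0}(T^{-\gamma_i}-1)}{\prod_{\gamma_i>0}(T^{\gamma_i}-1)}=\frac{q_\infty(T)}{q_0(T)},\qquad n=\deg q_0=\deg q_\infty .$$
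For $t\ne0,1$ put $u=t\prod\gamma_i^{\gamma_i}$ and
$$X_t=\Big\{y\in\mathbb P^{l-1}:\ y_1\cdots y_l\neq0,\quad \sum y_i=0,\quad \prod y_i^{\gamma_i}=u\Big\}.$$
This is a smooth hypersurface of dimension $\kappa=l-3$ in a torus.

Up to a Tate twist, the *hypergeometric motive* $H_t$ is $\mathrm{Gr}^W_\kappa H^\kappa_c(X_t)$, the image of $H^\kappa_c(X_t)$ in the cohomology of a smooth compactification. (For $\kappa=0$ one removes a trivial summand.) The $H_t$ form the hypergeometric local system of rank $n$. Its monodromies at $0$ and $\infty$ are companion matrices of $q_0$ and $q_\infty$. Its monodromy at $1$ is a reflection for even $\kappa$ and a transvection for odd $\kappa$. See [RRV, §§2–4], [BCM] and [Ka, §8.4].

Fix primes $p\neq\ell$. For $t\in\mathbb Q_p$, let $F_p$ be the Frobenius polynomial on the inertia invariants of the $\ell$-adic realization of $H_t$. The conductor exponent is
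$$c_p=n-\deg F_p+\operatorname{Sw}(H_t).$$
Put $s(d)=1$ if $p\nmid d$, and $s(d)=1+\operatorname{ord}_pd+\frac1{p-1}$ if $p\mid d$. Let $\sigma_0$ be the sum of $s(\text{order of }\zeta)$ over the roots $\zeta$ of $q_0$, counted with multiplicity. Define $\sigma_\infty$ likewise from $q_\infty$. Put $k_{\rm crit}=\sigma_\infty-\sigma_0$ and
$$\sigma(k)=\sigma_0+\min(0,k)-\min(0,k-k_{\rm crit}).$$
The graph of $\sigma$ consists of two plateaus joined by a ramp.

**Conjecture** (Roberts–Rodriguez Villegas [RRV, §13]). *Suppose $\operatorname{ord}_p(t-1)\le0$, and let $k=\operatorname{ord}_pt$. Then $c_p\le\sigma(k)-\deg F_p$, with equality if $p\nmid k$.*

They also predict that for $p\nmid k$ the polynomial $F_p$ has no factor beyond the one coming from the degeneration at the cusp.

### 1.2 Previous results

For $l=3$ the motive comes from a trinomial, and the equality follows from the discriminant formulas of Llorente, Nart and Vila [LNV]. Wild ramification has been computed for particular rank two families arising from generalized Fermat equations; see [PV] and [CPV]. Golfieri Madriaga, Pacetti and Rodriguez Villegas [GPR] establish the expected behaviour at tame primes in rank two. To my knowledge, neither half of the conjecture was known in general.

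### 1.3 New results

**Theorem A.** *Let $\gamma$ and $p$ be arbitrary, let $t\in\mathbb Q_p\setminus\{0,1\}$, and let $k=\operatorname{ord}_pt$.*

1. *If $p\nmid k$, then $c_p=\sigma(k)-\deg F_p$.*
2. *If $p\nmid k$, then $F_p$ is the Frobenius polynomial on the monodromy invariants at the cusp, in the sense of Proposition 4.1. With $a=k-k_{\rm crit}$,*
$$\deg F_p=\begin{cases}\deg\gcd(q_0,\,T^{a}-1)&\text{if }a>0,\\ \deg\gcd(q_\infty,\,T^{-a}-1)&\text{if }a<0.\end{cases}$$
3. *If $\operatorname{ord}_p(t-1)\le0$, then $c_p\le\sigma(k)-\deg F_p$. The same holds if $\operatorname{ord}_p(t-1)>0$, provided $p$ or $\kappa$ is odd.*

Parts 1 and 3 prove the conjecture, and part 3 extends it to most of the excluded residue class. When $p\mid k$, the exact value of $c_p$ depends on more than $k$, and we do not determine it.

For example, take the mirror quintic $\gamma=(-5,1,1,1,1,1)$ with $5\nmid k$. Then $c_5=9$ for $k<0$, $c_5=9-k$ for $0<k<5$, and $c_5=3$ for $k>5$. For the Legendre family $\gamma=(-2,-2,1,1,1,1)$ at $t=2$ and $t=1/2$, we recover the classical conductors $2^5$ and $2^6$.

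Part 3 rests on Theorem 5.2, a mixed characteristic analogue, for lisse sheaves on a disc, of the Deligne–Laumon semicontinuity theorem [La]. Related results were known in equal characteristic [Hu] and in rank one [KLS].

### 1.4 Method

When $X_t$ is viewed as a toric hypersurface, its reductions modulo $p$ are supported on simplices of volumes $|\gamma_i|$. They are degenerate in the usual sense if $p\mid\gamma_i$.

Adolphson and Sperber [AS] met this obstacle for exponential sums over finite fields. Their remedy is to use the lattice $N$ generated by the monomials that actually occur, up to prime-to-$p$ index. They test nondegeneracy with the derivations $E_\lambda(x^b)=\lambda(b)x^b$, for $\lambda\in\operatorname{Hom}(N,\mathbb Z)$.

We apply a similar test to the monomials $y_i$ together with the uniformizer. If $p\nmid k$, the test succeeds on every stratum. This gives a regular model over $\mathbb Z_p$ itself, with no base extension, to which the Kato–Saito conductor formula applies. For curves, similar models appear in [Do].

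### 1.5 Conventions

A *local field* $K$ is a complete discretely valued field of characteristic $0$ with algebraically closed residue field of characteristic $p$. Its normalized valuation is $v=v_K$, and $e_K=v(p)$. Extensions of local fields need not be algebraic. Swan conductors over $\mathbb Q_p$ are computed over the completion of $\mathbb Q_p^{\rm ur}$.

Swan conductors are unchanged by reduction modulo $\ell$, and are multiplied by $e$ in a tame extension of degree $e$. Let $M$ be a representation of dimension $r$ that factors through a finite group $G$. We use two further standard facts [Se1, III §6 and VI §2]:
$$\operatorname{Sw}_K M\le 2r\,v(|G|),\tag{1}$$
$$0\le\operatorname{Sw}_K\operatorname{Ind}_{L}^{K}M-\operatorname{Sw}_LM\le r\,v(\operatorname{disc}L/K).\tag{2}$$
Inequality (1) follows from the bound $e-1+v_L(e)$ for the different of a totally ramified extension $L$ of degree $e$.

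## 2. Level sets of monomials

Let $O$ be $\mathbb Z_p$ or the ring of integers of a local field, with fraction field $K$ and uniformizer $\pi$. Let $P$ be smooth and projective over $O$ of relative dimension $d$. Let $D$ be a relative simple normal crossings (SNC) divisor on $P$, and let $m$ be a unit on $P\setminus D$. Fix $u=\varepsilon\pi^a$ with $\varepsilon\in O^\times$ and $p\nmid a$. Put
$$X=\{m=u\}\subset(P\setminus D)_K .$$

We replace $\pi$ by a variable $s$. Give $P\times\mathbb A^1$ the boundary $(D\times\mathbb A^1)\cup\{s=0\}$, and put $f=m/(\varepsilon s^a)$.

By principalization of monomial ideals [Go], there is a sequence $\mathcal P\to P\times\mathbb A^1$ of blow-ups of intersections of boundary components such that $f$ becomes a morphism $\mathcal P\to\mathbb P^1$. The scheme $\mathcal P$ is smooth over $O$ with relative SNC boundary. Put
$$\mathcal Y=f^{-1}(1),\qquad P'=\mathcal P\cap\{s=\pi\},\qquad X'=\mathcal Y\cap P'.$$

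**Lemma 2.1.** *The scheme $\mathcal Y$ is smooth over $O$ with relative SNC boundary. The scheme $X'$ is regular, and is proper and flat over $O$. Its boundary is an SNC divisor with complement $X$.*

*Proof.* Let $y$ be a geometric point of $\mathcal Y$, with image $x$ in $P\times\mathbb A^1$. For the first claim we must show that $df\neq0$ at $y$ along the stratum of $y$.

If $s\ne0$ at $y$, then near $y$ the scheme $\mathcal P$ is a product with the $s$-line, and $s\partial_sf=-af\neq0$.

Otherwise let $x_0=s,x_1,\dots,x_r$ be local equations of the boundary at $x$. Then $f$ is a unit at $x$ times a monomial $x^b$ with $b_0=-a$. The fibre over $x$ of the stratum of $y$ is a torus, with character lattice
$$N=\{c\in\mathbb Z^{r+1}: x^c\text{ is a unit at }y\}.$$
On this torus $f$ is a constant times $x^b$. We have $b\in N$, and $b\notin pN$ because $p\nmid a$. Hence some $\lambda\in\operatorname{Hom}(N,\mathbb Z)$ has $p\nmid\lambda(b)$. Then $E_\lambda f=\lambda(b)f\ne0$, which proves the first claim.

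At a closed point of $X'$ we have $s=0$. So $s-\pi$ restricts to $-\pi$ on the stratum of $\mathcal Y$ through that point. That stratum is smooth over $O$. Hence $s-\pi$ and the boundary equations are part of a regular system of parameters of $\mathcal Y$. On $X'$, the function $\pi=s$ is a unit times a monomial in the boundary equations. The remaining claims follow. ∎

Now let $K$ be a local field, and write $\operatorname{Sw}(X)=\sum_i(-1)^i\operatorname{Sw}H^i_c(X_{\bar K},\mathbb Q_\ell)$. For any model $X'$ with the properties in Lemma 2.1, the Kato–Saito conductor formula states that
$$(-1)^{d-1}\operatorname{Sw}(X)=\deg c_d^{\rm loc}\big(\Omega^1_{X'/O}(\log/\log)\big).\tag{3}$$
The Chern class is localized on the special fibre. See [KS1, Theorem 6.2.5] for proper $X$, and [KS2, (0.7) and §§4–5] in general.

**Proposition 2.2.** *Let $Z\subset P$ be the zero scheme of the section $\omega=d\log m$ of $\Omega^1_{P/O}(\log D)$, and assume $\dim Z\le1$. Let $X^{\rm cl}$ be the closure of $X$ in $P$. Then $Z\cap X^{\rm cl}$ lies in the special fibre, and*
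$$(-1)^{d-1}\operatorname{Sw}(X)=\deg\,(X^{\rm cl}\cdot[Z]).$$

*Proof.* The map $\rho:P'\to P$ is a log blow-up, so it is log étale. Therefore $\Omega^1_{P'/O}(\log/\log)=\rho^*\Omega^1_{P/O}(\log D)$. The conormal sequence of $X'=\{f=1\}$ reads
$$0\to\mathcal O_{X'}\xrightarrow{\ \omega\ }\rho^*\Omega^1_{P/O}(\log D)|_{X'}\to\Omega^1_{X'/O}(\log/\log)\to0 .$$
The generic fibre of $X'$ is log smooth, so $\omega$ does not vanish on it. Since $\rho(X')=X^{\rm cl}$, the first claim follows.

By the exact sequence, the class in (3) is the localized top Chern class of the section $\omega$, applied to $[X']$. This operation commutes with proper push-forward and with intersection by Cartier divisors [Fu, §§14.1, 20.1]. It sends $[P]$ to $[Z]$, because $Z$ has the expected codimension. As $\rho_*[X']=[X^{\rm cl}]$, the formula follows. ∎

For a related use of localized Chern classes to compute discriminants, see [Er].

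## 3. The equality

Part 1 of Theorem A is the case $e_K=1$ of the following theorem. The general case is needed in §6.

**Theorem 3.1.** *Let $K$ be a local field, and let $t\in K^\times$ with $p\nmid v(t)$. Then*
$$\operatorname{Sw}_K(H_t)=e_K\big(\sigma(v(t)/e_K)-n\big).$$

*Proof.* For $d\ge1$, put $w_d=\varphi(d)(s(d)-1)$ and $T_d=\{i:d\mid\gamma_i\}$. Let $m_+(d)$ and $m_-(d)$ count the $i\in T_d$ with $\gamma_i>0$ and with $\gamma_i<0$. Let $\mu_d$ be the smaller of the two.

For $j\geq1$ we have $w_{p^j}=jp^j-(j-1)p^{j-1}$. Summing gives
$$\sum_{d\mid g}w_d=g\operatorname{ord}_pg.\tag{4}$$
Hence $\sigma_0-n=A-C$ and $\sigma_\infty-n=B-C$, where
$$A=\sum_{\gamma_i>0}\gamma_i\operatorname{ord}_p\gamma_i,\qquad B=\sum_{\gamma_i<0}|\gamma_i|\operatorname{ord}_p\gamma_i,\qquad C=\sum_d\mu_dw_d .$$
In particular $k_{\rm crit}=B-A$ is divisible by $p$. So $v(u)=v(t)-e_Kk_{\rm crit}$ is prime to $p$.

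**Step 1: the open variety.** Apply Proposition 2.2 to $P=\{\sum y_i=0\}\subset\mathbb P^{l-1}_O$, with $D=\{\prod y_i=0\}$ and $m=\prod y_i^{\gamma_i}$.

The bundle $\Omega^1_{P/O}(\log D)$ is the quotient of $\{c\in\mathcal O^l:\sum c_i=0\}$ by the tautological line spanned by $y$. The form $\omega$ is the class of $\gamma$. Since the $\gamma_i$ have gcd $1$, the scheme $Z$ is the $O$-point $y=\gamma$.

The divisor $X^{\rm cl}$ has the primitive equation
$$\pi^{-\min(0,v(u))}\Big(\prod_{\gamma_i>0}y_i^{\gamma_i}-u\prod_{\gamma_i<0}y_i^{-\gamma_i}\Big)=0 .$$
At $y=\gamma$ the bracket equals $(1-t)\prod_{\gamma_i>0}\gamma_i^{\gamma_i}$. Since $v(t)\ne0$, we obtain
$$(-1)^\kappa\operatorname{Sw}(X_t)=e_KA+\min(0,v(t))-\min(0,v(u)).\tag{5}$$
It remains to show that the weights below $\kappa$ contribute $e_KC$ to (5).

**Step 2: the boundary strata.** Call $T\subset\{1,\dots,l\}$ *mixed* if it contains indices of both signs. Write $S$ for its complement and $g_T=\gcd(\gamma_i:i\in T)$.

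The nonzero cones in the normal fan of the Newton polytope of $X_t$ are
$$\Big\{c\in\mathbb R_{\ge0}^T:\ \sum\gamma_ic_i=0\Big\},$$
for proper mixed subsets $T$. Such a cone has dimension $|T|-1$, and it is the cone over a product of two simplices. The corresponding face of the polytope is a simplex with vertex set $S$.

Fix $i_0\in S$ and put $w=\prod_{i\in T}(y_i/y_{i_0})^{\gamma_i/g_T}$. The corresponding stratum of the toric closure of $X_t$ is
$$Z_T:\qquad\sum_{i\in S}y_i=0,\qquad w^{g_T}\prod_{i\in S}(y_i/y_{i_0})^{\gamma_i}=u .$$
If $|S|\le1$, then $g_T=1$ and $Z_T$ is empty (by convention if $S=\emptyset$).

Otherwise apply Proposition 2.2 to $\{\sum_Sy_i=0\}\times\mathbb P^1_w$. If $p\nmid g_T$, then $Z$ is empty. If $p\mid g_T$, then $Z$ is the line $\{y=\gamma|_S\}\times\mathbb P^1$ over $O/g_T$. This line has multiplicity $v(g_T)$, and $X^{\rm cl}$ has degree $g_T$ on it. In all cases (4) gives
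$$(-1)^{|S|}\operatorname{Sw}(Z_T)=g_T\,v(g_T)=e_K\sum_{d:\,T_d\supset T}w_d.\tag{6}$$

**Step 3: the weights of the strata.** We follow the method of Danilov and Khovanskii [DK]. For a $K$-variety $Y$, put
$$\mathcal E(Y)=\sum_{i,j}(-1)^i\operatorname{Sw}\big(\mathrm{Gr}^W_jH^i_c(Y_{\bar K})\big)\,q^{j/2}.$$
This is additive, and $\mathcal E(Y\times\mathbb G_m)=(q-1)\mathcal E(Y)$.

The closure $\bar Z_T=\bigsqcup_{T'\supset T}Z_{T'}$ is a quasi-smooth ample hypersurface in a simplicial projective toric variety. Its cohomology is pure, and is of Tate type outside the middle degree. So
$$\mathcal E(\bar Z_T)=(-1)^{|S|}\,b_T\,q^{(|S|-2)/2}$$
for some number $b_T$. Inclusion–exclusion gives
$$\mathcal E(Z_T)=(-1)^{|S|}\sum_{T'\supset T}b_{T'}\,q^{(l-|T'|-2)/2}.$$
Setting $q=1$ and comparing with (6) for every mixed $T$, we find $b_T=e_K\sum_{d:\,T_d=T}w_d$. Thus
$$\mathcal E(Z_T)=(-1)^{l-|T|}\,e_K\sum_{d:\,T_d\supset T}w_d\,q^{(l-|T_d|-2)/2}.\tag{7}$$

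**Step 4: summing over the boundary.** As in [BCM], refine the normal fan by the staircase triangulation. Order the set $I_+$ of positive indices and the set $I_-$ of negative indices. The new nonzero cones correspond to the nonempty chains $c$ in the poset $I_+\times I_-$ whose set of indices $T(c)$ is proper.

The resulting compactification $\bar X$ is quasi-smooth. The stratum attached to $c$ is $Z_{T(c)}\times\mathbb G_m^{|T(c)|-1-|c|}$.

We claim that, for $d>1$,
$$\sum_{c:\,T(c)\subset T_d}(-1)^{|T(c)|}(q-1)^{|T(c)|-1-|c|}=\sum_{0\le r<\mu_d}q^r.\tag{8}$$
Consider the chains that use exactly a given set of $i$ positive and $j$ negative indices. They are the lattice paths from $(1,1)$ to $(i,j)$ with steps $(1,0)$, $(0,1)$ and $(1,1)$. The exponent of $q-1$ is the number of diagonal steps.

The total weight of these paths is the coefficient of $x^{i-1}y^{j-1}$ in $((1-x)(1-y)-qxy)^{-1}$. This coefficient is $\sum_r\binom{i-1}r\binom{j-1}rq^r$. Claim (8) now follows by applying, with $m=m_\pm(d)$, the identity
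$$\sum_{i=1}^{m}(-1)^i\binom mi\binom{i-1}r=\begin{cases}(-1)^{r+1}&\text{if }r<m,\\0&\text{if }r\ge m.\end{cases}$$

Combining (7) and (8),
$$\mathcal E(\bar X)=\mathcal E(X_t)+(-1)^le_K\sum_dw_d\,q^{(l-|T_d|-2)/2}\sum_{r<\mu_d}q^r.\tag{9}$$
Since $|T_d|\ge2\mu_d$, every exponent in the last term is less than $\kappa/2$.

By the Lefschetz theorem for hypersurfaces in tori [DK, §3], $H^i_c(X_t)$ is zero or of Tate type for $i\ne\kappa$. So the exponents in $\mathcal E(X_t)$ are at most $\kappa/2$, and the coefficient of $q^{\kappa/2}$ is $(-1)^\kappa\operatorname{Sw}(H_t)$.

By Poincaré duality, $\mathcal E(\bar X)$ is symmetric about the exponent $\kappa/2$. It therefore equals $(-1)^\kappa\operatorname{Sw}(H_t)\,q^{\kappa/2}$. Setting $q=1$ in (9) and using $l=\kappa+3$ gives
$$\operatorname{Sw}(H_t)=(-1)^\kappa\operatorname{Sw}(X_t)-e_KC.$$
Together with (5), this is the theorem. ∎

## 4. The Euler factor

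Let $t\in\mathbb Q_p$ with $p\nmid k$. Write $u=\varepsilon p^a$ with $\varepsilon\in\mathbb Z_p^\times$, so that $a=k-k_{\rm crit}$. Let $W$ be the fibre of the hypergeometric local system at the $\mathbb Q_p((s))$-point $u=\varepsilon s^a$. Let $I$ be the inertia group of $\mathbb Q_p$, and let $I_0=\hat{\mathbb Z}(1)$ be the geometric inertia group at $s=0$.

**Proposition 4.1.** *There is an isomorphism $H_t^{\,I}\cong W^{I_0}$ of $\operatorname{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$-modules.*

*Proof.* Use the proper map $s:\mathcal Y\to\mathbb A^1_{\mathbb Z_p}$ of §2, and put $\mathcal Y_0=\{s=0\}$ and $\Lambda=\mathbb Z/\ell^b$. Work over $\mathbb Z_p^{\rm ur}$.

For $N$ prime to $p$, let $j_N$ be the map to $\mathcal Y$ from the cover of $\mathcal Y\setminus\mathcal Y_0$ obtained by adjoining $s^{1/N}$. Put
$$\Psi=\varinjlim_N\,(Rj_{N*}\Lambda)|_{\mathcal Y_0}.$$
The same construction applies to $X'$ and to $\mathcal Y_{\bar{\mathbb Q}_p}$. By Lemma 2.1, each of the three schemes is regular, and on each the divisor $s=0$ has SNC support. The components and multiplicities on the last two are induced from those on $\mathcal Y$.

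Write $\hat{\mathbb Z}'=\prod_{p'\ne p}\mathbb Z_{p'}$. By absolute purity [Fj], the stalk at a point lying on $r$ components is in each case
$$R\Gamma\big(\hat{\mathbb Z}'(1)^r,\ \varinjlim\Lambda^{\mu_N}\big),$$
where the action is given by the multiplicities. So $\Psi$ restricts to the other two complexes.

The cohomology sheaves of $\Psi$ are lisse and tame on the open strata of $\mathcal Y_0$. These strata are complements of relative SNC divisors in smooth proper schemes. Hence [SGA7, XIII §2.1]
$$H^*(\mathcal Y_{0,\bar{\mathbb F}_p},\Psi)\cong H^*(\mathcal Y_{0,\bar{\mathbb Q}_p},\Psi).$$

By proper base change, the left side is the module of wild inertia invariants in $H^*(X'_{\bar{\mathbb Q}_p})$. The right side is the module of invariants of $\mathbb Z_p(1)\subset I_0$ in the cohomology of the geometric fibre of $\mathcal Y$ over $\mathbb Q_p((s))$. The isomorphism is equivariant for the map of Galois groups defined by $s^{1/N}\mapsto p^{1/N}$. This map sends $I_0$ onto tame inertia.

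The same argument applies to each intersection of boundary components not contained in $\mathcal Y_0$. The constant sheaves on these intersections resolve the extension by zero of $\Lambda$. So we obtain a compatible isomorphism for the compactly supported cohomology of the open fibres.

Now pass to $\mathbb Q_\ell$, take the image of $H_c^\kappa\to H^\kappa$, and take invariants under tame inertia. ∎

If $a>0$, a generator of $I_0$ acts on $W$ by the $a$-th power of the companion matrix of $q_0$. That matrix has one Jordan block for each eigenvalue. So $\dim W^{I_0}$ is the number of distinct roots $\zeta$ of $q_0$ with $\zeta^a=1$. The case $a<0$ is the same with $q_\infty$. This proves part 2 of Theorem A.

## 5. Semicontinuity in mixed characteristic

**Lemma 5.1.** *Let $E$ be a complete discretely valued field of characteristic $(0,p)$, with any residue field. There is a local field $E^\sharp\supset E$ of ramification index $1$ with the following property. For every local field $L\supset E$ and every Galois representation $M$ of $E$ of dimension $r$ over $\mathbb F_\ell$,*
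$$\operatorname{Sw}_LM+r\le e_{L/E}\,(\operatorname{Sw}_{E^\sharp}M+r).$$

*Proof.* Let $G_E^b$ be the non-logarithmic Abbes–Saito filtration, and put
$$\operatorname{dt}_EM=r+\int_1^\infty\operatorname{codim}M^{G_E^b}\,db.$$
By [AbS, Proposition 3.7], this equals $\operatorname{Sw}M+r$ when the residue field is perfect. By the same proposition, $G_L^{eb}$ maps into $G_E^b$, where $e=e_{L/E}$. Hence $\operatorname{dt}_L\le e\operatorname{dt}_E$.

Saito [Sa, §2] constructs an extension of $E$ of ramification index $1$, with perfect residue field, that preserves the ramification groups for $b>1$. Let $E^\sharp$ be the completion of its maximal unramified extension. ∎

For a local field $K$, we write $K(z)^\sharp$ for $E^\sharp$, where $E$ is the completion of $K(z)$ for the Gauss valuation.

**Theorem 5.2.** *Let $\mathcal F$ be a lisse $\mathbb F_\ell$-sheaf on the closed unit disc $\operatorname{Spec}K\langle z\rangle$. Then, for every $z_0\in O_K$,*
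$$\operatorname{Sw}_K(\mathcal F_{z_0})\le\operatorname{Sw}_{K(z)^\sharp}(\mathcal F).$$

*Proof.* After a translation we may assume $z_0=0$. Let $\mathbf k$ be the residue field of $K$, and let $\mathbf k'$ be the completed algebraic closure of $\mathbf k((z))$. Put $K'=K\otimes_{W(\mathbf k)}W(\mathbf k')$.

The Teichmüller point $[z]\in K'$ defines an embedding $E\to K'$ of ramification index $1$. By Lemma 5.1 it suffices to show that
$$\Delta:=\operatorname{Sw}_{K'}(\mathcal F_{[z]})-\operatorname{Sw}_K(\mathcal F_0)\ge0 .$$
A tame extension of $K$ of degree $e$ multiplies $\Delta$ by $e$. So it is enough to prove $\Delta\ge-r$, where $r$ is the rank of $\mathcal F$.

Let $\mathcal F$ be given by a torsor under a finite group $G$ and an $\mathbb F_\ell[G]$-module $M$. Let $\chi$ be the Brauer character of $M$, extended by zero to all of $G$.

**Step 1: passage to characteristic $p$.** Let $K_\infty/K$ be the cyclotomic $\mathbb Z_p$-extension, with group $\Gamma$. Its field of norms [Wi] is $\mathbf k((T))$, on which $\Gamma$ acts faithfully and $\mathbf k$-linearly.

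The perfectoid algebra $\hat K_\infty\langle z^{1/p^\infty}\rangle$ tilts to the completed perfection of
$$R=\mathbf k[z][[T]][1/T].$$
Tilting and completed perfection both preserve the category of finite étale algebras [Sch, Theorem 7.9 and Lemma 7.5]. Our torsor therefore gives a $G$-torsor $\mathcal B$ over $R$ with a commuting action of $\Gamma$. Here $\Gamma$ fixes $z$.

Tilting is compatible with evaluation at $0$ and at $[z]$, and with fields of norms [Wi, §4]. So the fields of norms of the two fibres of the torsor are
$$N=\mathcal B/z\mathcal B\quad\text{over }\mathbf k((T)),\qquad N'=\mathcal B\otimes_R\mathbf k'((T))\quad\text{over }\mathbf k'((T)).$$

For $1\ne h\in G\times\Gamma$, put $j(h)=\sum\operatorname{ord}_\varpi(h\varpi/\varpi-1)$. The sum runs over the field factors $\mathbf k((\varpi))$ of $N$ that are stable under $h$. Define $j'(h)$ likewise from $N'$. We claim that, for the Haar probability measure on $\Gamma$,
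$$\operatorname{Sw}_K(\mathcal F_0)=\frac1{|G|}\int_\Gamma\sum_{g\in G}j(g,\theta)\,(r-\chi(g))\,d\theta.\tag{10}$$

Indeed, the stabilizer $\mathcal G\subset G\times\Gamma$ of a factor is the Galois group over $K$ of a finite extension of $K_\infty$. Its lower ramification groups are
$$\mathcal G[x]=\{h:\operatorname{ord}_\varpi(h\varpi/\varpi-1)\ge x\}$$
by [Wi, §3.3]. Hence, for the Haar probability measure on $\mathcal G$,
$$\operatorname{Sw}_K(\mathcal F_0)=\int_0^\infty\frac{\operatorname{codim}M^{\mathcal G[x]}}{(\mathcal G:\mathcal G[x])}\,dx=\int_{\mathcal G}\operatorname{ord}_\varpi(h\varpi/\varpi-1)\,(r-\chi(h))\,dh .$$
Averaging over the factors gives (10). The same formula holds for $\mathcal F_{[z]}$ with $j'$ in place of $j$.

**Step 2: $j'-j$ is a virtual character.** Now regard $\mathbf k'$ as a valued field with $|z|<1$. Elements of $R$ converge on the punctured open unit $T$-disc over $\mathbf k'$. So $\mathcal B$ defines a $\Gamma$-equivariant $G$-torsor over this punctured disc. Extend it by normalization to a finite cover of the open disc.

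The algebra $N$ defines a second such cover. It is a disjoint union of open discs, with the uniformizers $\varpi$ as coordinates.

These two covers are equivariantly isomorphic near $|T|=1$. To see this, let $\mathcal R$ be the ring of series $\sum_{i\in\mathbb Z}a_iT^i$, with $a_i\in\mathbf k[[z]]$, that converge on some annulus $\rho_0\le|T|<1$. This integral Robba ring is a henselian discrete valuation ring, with uniformizer $z$ and residue field $\mathbf k((T))$.

The finite étale $\mathcal R$-algebras $\mathcal B\otimes_R\mathcal R$ and $N\otimes_{\mathbf k((T))}\mathcal R$ both reduce to $N$. The identity of $N$ lifts to a unique isomorphism between them, which is therefore equivariant. It is defined over some annulus $\rho_0\le|T|<1$, and this annulus is $\Gamma$-stable.

Choose $\rho\in|\mathbf k'^\times|$ with $\rho_0<\rho<1$. Let $Y$ and $Y_0$ be the parts of the first and second cover over the disc $\mathbb D=\{|T|\le\rho\}$. Let $\Sigma$ and $\Sigma_0$ be their fibres over $T=0$.

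We use Huber's trace formula ([Hub, Theorem 6.3]; see also [Mi, Remark 3.29]). It applies to an automorphism with finitely many fixed points of a smooth affinoid curve. It says that the trace on $H^*_c$, minus the number of fixed points counted with multiplicity, is a sum of boundary terms. These terms depend only on the action on the valuation rings at the boundary points of the universal compactification. In particular they agree for $Y$ and $Y_0$.

Let $h=(g,\theta)$ with $\theta\ne1$. The series $\theta T-T$ is a power of $T$ times a unit of $\mathbf k[[T]]$. So all fixed points of $h$ lie over $T=0$.

The completed local fields of $Y$ at the points of $\Sigma$ are the factors of $N'$. Hence $h$ has $j'(h)+|\Sigma^h|$ fixed points on $Y$, counted with multiplicity. On $Y_0$ it has $j(h)+|\Sigma_0^h|$ fixed points, and its trace on $H_c^*(Y_0)$ is $|\Sigma_0^h|$. Therefore
$$j'(h)-j(h)=\operatorname{Tr}(h\mid\vartheta),\qquad\text{where }\vartheta=[H^*_c(Y,\mathbb Q_\ell)]-[\mathbb Q_\ell^\Sigma].\tag{11}$$

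**Step 3: positivity.** The group $\Gamma\cong\mathbb Z_p$ is divisible by every integer prime to $p$. So it acts through a finite $p$-group on any finitely generated $\mathbb Z_\ell$-module, and taking $\Gamma$-invariants of such modules is exact.

We have $\vartheta^G=[H_c^*(\mathbb D)]-[\mathbb Q_\ell]=0$. So (10) and (11) give
$$\Delta=-\frac1{|G|}\sum_g\chi(g)\operatorname{Tr}(g\mid\vartheta^\Gamma).$$

Let $\mathcal M$ be the sheaf on $\mathbb D^*=\mathbb D\setminus\{0\}$ defined by $M$ and the torsor $Y\setminus\Sigma$. We claim that
$$\Delta=-\sum_i(-1)^i\dim H^i_c(\mathbb D^*,\mathcal M)^\Gamma .$$
Both sides are additive in $M$. Projective modules span the Grothendieck group of $\mathbb F_\ell[G]$ rationally [Se2, §16.1]. So we may assume $M$ is projective. In that case
$$H^i_c(\mathbb D^*,\mathcal M)=\big(H_c^i(Y\setminus\Sigma,\mathbb F_\ell)\otimes M\big)^G,$$
and the claim is the usual formula for this dimension in terms of Brauer characters.

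Finally, $H^i_c(\mathbb D^*,\mathcal M)$ vanishes unless $i\in\{1,2\}$, and $\dim H^2_c\le r$ by Poincaré duality. So $\Delta\ge-r$. ∎

## 6. The inequality

We now compare a given point with points to which Theorem 3.1 applies.

**Proposition 6.1.** *Let $K_0$ be a local field, and let $\Xi\subset K_0$ be a finite set of elements of valuation $\le0$. Let $\mathcal F$ be a lisse $\mathbb F_\ell$-sheaf on $\mathbb A^1_{K_0}\setminus\Xi$. For $e>1$, let $S_e$ be the supremum of $\operatorname{Sw}_L(\mathcal F_x)$, taken over local fields $L\supset K_0$ of ramification index $e$ and over $x\in L$ with $v_L(x)=-1$. Then*
$$\operatorname{Sw}_{K_0}(\mathcal F_0)\le\limsup_{e\to\infty,\ p\nmid e}S_e/e .$$

*Proof.* Let $r$ be the rank of $\mathcal F$ and $G$ its monodromy group. Put $h(x)=\prod(x-b)$, where $b$ runs over the units in $\Xi$, and let $\delta=\deg h$. Fix an integer $m\ge1$ and put
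$$Q=p(m+\delta),\qquad N=pm+(m+1)(Q+1).$$
Let $K/K_0$ be tame of degree $e>2N+2$, with uniformizer $\pi$. Normalize $v$ by $v(\pi)=1$.

**Step 1: an étale cover of the disc.** We adapt Abhyankar's construction of étale covers of the affine line. Put
$$\phi(x)=\psi(x)^p-\frac{\pi^N}x,\qquad\psi(x)=\frac{\pi^mx^{m+\delta}}{h(x)} .$$
The rational function $\phi$ has degree $Q+1$. Let $U=\{|\phi|\le1\}$.

If $v(x)>N$, then $|\phi(x)|>1$. So on $U$ we have $v(x)\le N$, and hence $|\psi|\le1$. It follows that on $U$
$$-1\le v(x)\le N,\qquad v(x-b)\le m\quad\text{for each root }b\text{ of }h.\tag{12}$$

We have $\phi'=p\,\psi^p\cdot\psi'/\psi+\pi^N/x^2$. On $U$, the first term has valuation at least $e-N$, and the second has valuation at most $N+2$. Thus $v(\phi')\le N+2$ on $U$. So $\phi$ makes $U$ a finite étale cover of the closed unit disc.

Put $x=\pi^{m+1}y$. The equation $\phi(x)=0$ becomes $y^{Q+1}=h(\pi^{m+1}y)^p$. By Hensel's lemma it has $Q+1$ roots $y_i\in O_K$.

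**Step 2: two applications of semicontinuity.** Let $K'=K(\alpha)^\sharp$, for a new variable $\alpha$. Let $\mathcal G$ be the pull-back of $\mathcal F$ by $x\mapsto x+\pi^{m+1}\alpha$. By (12), $\mathcal G$ is lisse on $U_{K'}$.

The pull-back of $\mathcal F$ by $\alpha\mapsto\pi^{m+1}(y_i+\alpha)$ is lisse on the unit $\alpha$-disc. Apply Theorem 5.2 to it at the point $\alpha=-y_i$. This shows that the stalk of $\mathcal G$ at each zero of $\phi$ has Swan conductor at least $e\operatorname{Sw}_{K_0}(\mathcal F_0)$.

Now apply Theorem 5.2 to $\phi_*\mathcal G$ over $K'$, at the point $0$. With $L=K'(z)^\sharp$, we get
$$(Q+1)\,e\operatorname{Sw}_{K_0}(\mathcal F_0)\le\operatorname{Sw}_L(\phi_*\mathcal G).\tag{13}$$

**Step 3: the generic fibre.** Put $\xi=\pi x$ and $\tilde h(\xi)=\prod(\xi-\pi b)$. The equation $\phi(x)=z$ is equivalent to the vanishing of the monic integral polynomial
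$$\Phi(\xi)=\pi^{p\delta+1}\,x\,h(x)^p\,(\phi(x)-z)=\xi^{Q+1}-(\pi^{N+1}+z\xi)\,\tilde h(\xi)^p .$$
At a root we have $\Phi'(\xi)=\pi^{p\delta}xh(x)^p\phi'(x)$. By Step 1, its valuation is at most
$$c=p\delta(m+1)+2N+2,$$
which does not depend on $e$.

Write $L[\xi]/(\Phi)=\prod L_j$. By (2),
$$\operatorname{Sw}_L(\phi_*\mathcal G)\le\sum_j\operatorname{Sw}_{L_j}(\mathcal G)+r(Q+1)c .$$

Modulo $\pi$ we have $\Phi\equiv\xi^{p\delta+1}(\xi^{pm}-z)$. So the fields $L_j$ are of two kinds.

* Those in which $\xi$ is a unit have total degree $pm$ over $L$. In them the residue of $\xi$ is transcendental over the residue field of $K'$. So $L_j$ extends the Gauss completion of $K'(\xi)$, with ramification index $[L_j:L]$. In $K'(\xi)^\sharp$, the element $x+\pi^{m+1}\alpha$ has valuation $-1$. Lemma 5.1 therefore gives $\operatorname{Sw}_{L_j}(\mathcal G)\le[L_j:L]\,(S_e+r)$.
* The others have total degree $p\delta+1$ over $L$. For them, (1) gives $\operatorname{Sw}_{L_j}(\mathcal G)\le2r\,[L_j:L]\,e\,v_{K_0}(|G|)$.

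Substitute these bounds in (13) and divide by $(Q+1)e$:
$$\operatorname{Sw}_{K_0}(\mathcal F_0)\le\frac{S_e+r+rc}{e}+\frac{2r(p\delta+1)\,v_{K_0}(|G|)}{Q+1}.$$
Let $e\to\infty$, and then let $m\to\infty$. ∎

**Proof of Theorem A, part 3.** We must show that $\operatorname{Sw}(H_t)\le\sigma(k)-n$. By part 1 we may assume $p\mid k$. Let $\bar{\mathcal H}$ be the reduction modulo $\ell$ of a lattice in the hypergeometric local system.

Suppose first that $\operatorname{ord}_p(t-1)\le0$. Let $K_0$ be the completion of $\mathbb Q_p^{\rm ur}$, and let $\mathcal F$ be the pull-back of $\bar{\mathcal H}$ by $x\mapsto t(1+x)$. Its singular points are $-1$ and $t^{-1}-1$, and both have valuation $\le0$.

If $L/K_0$ has ramification index $e$ and $v_L(x)=-1$, then $v_L(t(1+x))=ek-1$. This is prime to $p$. By Theorem 3.1,
$$S_e/e=\sigma(k-1/e)-n.$$
Proposition 6.1 and the continuity of $\sigma$ give the result.

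Suppose now that $\operatorname{ord}_p(t-1)>0$, so that $k=0$. Put $\nu=\ell$ if $\kappa$ is odd, and $\nu=2$ if $\kappa$ is even. By hypothesis $p\nmid\nu$. The monodromy of $\bar{\mathcal H}$ at $1$ has order dividing $\nu$.

Enlarge $K_0$ tamely so that it contains $w=(t-1)^{1/\nu}$. Let $\mathcal F$ be the pull-back of $\bar{\mathcal H}$ by $x\mapsto1+(w+x)^\nu$. It extends to a lisse sheaf across $x=-w$, and its remaining singular points are units.

If $v_L(x)=-1$, the parameter $1+(w+x)^\nu$ has valuation $-\nu$, which is prime to $p$. By Theorem 3.1, $S_e/e$ tends to $e_{K_0}(\sigma(0)-n)$. Since $\operatorname{Sw}_{K_0}(\mathcal F_0)=e_{K_0}\operatorname{Sw}(H_t)$, Proposition 6.1 completes the proof. ∎
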